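\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Essential Lagrangians in Koras--Russell threefolds\\ and in iterated suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}

In this paper, we prove a conjecture of Auroux, Bai and Pomerleano: the Koras--Russell threefold $x+y(x^2+z^3)+t^2=0$ and its suspension contain compact immersed Lagrangians with non-zero Floer cohomology.
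We prove the same for every threefold $x+y(x^d+z^a)+t^b=0$ with $d,a,b\geq 2$, for all of their iterated suspensions, and for all iterated suspensions of the contractible surfaces of tom Dieck--Petrie and Kaliman--Makar-Limanov.
The Lagrangians are exact, and they bound no holomorphic disk with one corner.

\tableofcontents

\section{Introduction}

\subsection{Introduction}
An affine variety can be diffeomorphic to $\R^{2n}$ without being biholomorphic to $\C^n$.
By a theorem of Eliashberg and Gromov \cite{EG}, symplectic topology can detect this.
Seidel and Smith \cite{SS} did so with a non-displaceable Lagrangian torus, and McLean \cite{McL} did so with symplectic cohomology.

We study two classical sources of such varieties.
The first is the family of Koras--Russell threefolds \cite{KR}.
Those of the {\em second kind} are given by
\begin{equation}\label{eqn KR}
x+y(x^d+z^a)^\nu+t^b=0,\qquad d,a,b\geq 2,\quad \nu\geq 1,\quad \gcd(a,bd)=1.
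\end{equation}
They are diffeomorphic to $\R^6$, and they are not algebraically isomorphic to $\C^3$ \cite{KML}.
The second source is {\em suspension}, which replaces a hypersurface $\{p=0\}$ by $\{uv=p\}$.
The suspension of a smooth contractible hypersurface is again contractible, and Kaliman and Zaidenberg \cite[Question A]{KZ} asked whether this produces exotic affine spaces.

Recently, Auroux, Bai and Pomerleano \cite{ABP} proved that the suspension of one tom Dieck--Petrie surface is not biholomorphic to $\C^4$.
They found a monotone immersed Lagrangian in it and classified its disks of Maslov index $2$.
They then considered
\[H'=\{x+y(x^2+z^3)+t^2=0\}\subset\C^4,\qquad M'=\{uv=x+y(x^2+z^3)+t^2\}\subset \C^6.\]
On the basis of mirror symmetry, they conjectured that $H'$ and $M'$, with suitable Stein potentials, contain compact Floer-theoretically essential immersed Lagrangians \cite[Conjecture 1.5]{ABP}.

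Our argument differs from theirs in that it involves no enumeration of disks.
We construct {\em exact} immersed Lagrangians.
For these, the only obstruction to Floer theory is a {\em teardrop}, i.e., a holomorphic disk with one corner.
On $H'$ and $M'$, the function $y^2z^3$ winds at most once along the boundary of a teardrop, whereas all of its zeros are multiple.
Thus, a teardrop misses the zero set of this function.
It then lifts to a covering space in which the Lagrangian is embedded, and this is impossible.

The fact that a multiple zero forces several corners is visible in \cite[Proposition 3.4]{ABP}.
A related phenomenon was found by Casals and Murphy \cite{CM}, who showed that the hypersurfaces $x^ay^b+\sum z_i^2=1$ with coprime $a,b\geq2$ contain exact Lagrangians, while those with $a=1<b$ are flexible.

\subsection{Results}
We call an immersed Lagrangian {\em essential} if its Floer cohomology is defined and is non-zero.
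In Sections \ref{section construction} and \ref{section teardrops}, we prove the conjecture.

\begin{theorem}[see Theorem \ref{thm main}]\label{thm intro 1}
For suitable Stein potentials, $H'$ and $M'$ contain essential exact Lagrangian immersions of $S^1\times S^2$ and $S^1\times S^4$, respectively.
\end{theorem}

We then extend Theorem \ref{thm intro 1} in two directions.
Throughout the paper, we fix a polynomial
\[q(t)=t_1^{b_1}+\cdots+t_r^{b_r},\qquad r\geq 1,\quad b_i\geq 2.\]
After a linear change of coordinates, a suspension adds two squares to the defining equation.
Hence, any family of hypersurfaces $\{p+q=0\}$, with $q$ arbitrary, is closed under suspension.

The first generalization allows all exponents.

\begin{theorem}[see Theorem \ref{thm first}]\label{thm intro 2}
Let $d,a\geq 2$.
For a suitable Stein potential, the hypersurface $\{x+y(x^d+z^a)+q(t)=0\}$ contains an essential exact Lagrangian immersion of $S^1\times S^{r+1}$.
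This applies to every Koras--Russell threefold \eqref{eqn KR} with $\nu=1$, and to all of its iterated suspensions.
\end{theorem}

The second generalization concerns the polynomials
\begin{equation}\label{eqn p}
p(x,y,z)=\frac{(z^mx+\alpha(z))^k-(z^my+\beta(z))^l-z}{z^m},\qquad k,l\geq 2,\quad m\geq 1.
\end{equation}
Here $\alpha$ and $\beta$ are polynomials with $\alpha(0)=\beta(0)=1$ and $\alpha^k-\beta^l\equiv z \bmod z^m$.
For coprime $k$ and $l$, these are the equations of Kaliman and Makar-Limanov for contractible surfaces of logarithmic Kodaira dimension one; see the survey \cite{Zai}.
The case $m=1$ gives the tom Dieck--Petrie surfaces.

\begin{theorem}[see Theorem \ref{thm second}]\label{thm intro 3}
For a suitable Stein potential, the hypersurface $\{p+q(t)=0\}$ contains an essential exact Lagrangian immersion of $S^1\times S^{r+1}$.
This applies to all iterated suspensions of all the surfaces $\{p=0\}$.
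\end{theorem}

The variety treated in \cite{ABP} is the case $(k,l,m)=(3,2,1)$, $q=t_1^2+t_2^2$.
The three theorems have the following consequence, by Corollary \ref{cor consequences}.

\begin{corollary}
Each variety in Theorems \ref{thm intro 1} -- \ref{thm intro 3} has non-zero symplectic cohomology over $\Z/2$.
It is neither symplectomorphic nor biholomorphic to affine space.
\end{corollary}

\begin{remark}
Our Lagrangians are immersed, as in the conjecture, and we do not claim that embedded ones exist.
We also make no claim about the threefolds \eqref{eqn KR} with $\nu\geq 2$, or about the cubic $x+x^2y+z^2+t^3=0$.
For the cubic, the function corresponding to $y^2z^3$ is $yz^2$.
It has simple zeros, so the winding number argument does not apply.
\end{remark}

Section \ref{section preliminaries} collects the background on Stein potentials and immersed Floer theory.
Section \ref{section construction} constructs the Lagrangians, and Section \ref{section teardrops} proves Theorem \ref{thm intro 1}.
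Theorems \ref{thm intro 2} and \ref{thm intro 3} are proved in Sections \ref{section first} and \ref{section second}.

\section{Preliminaries}\label{section preliminaries}

\subsection{Stein potentials}
Let $X$ be a smooth affine variety with complex structure $J$.
We abbreviate ``plurisubharmonic'' to ``psh''.
For a smooth function $\phi$, we put
\[\lambda_\phi=-d\phi\circ J,\qquad \omega_\phi=d\lambda_\phi.\]
If $h$ is holomorphic and non-zero, and $\phi=G(\log|h|)$, then
\begin{equation}\label{eqn lambda}
\lambda_\phi=G'(\log|h|)\,d\arg h.
\end{equation}

\begin{definition}
A {\em Stein potential} is a smooth, exhausting, strictly psh function.
It is {\em admissible} if it equals $c_1\rho-c_2$ outside a compact set, where $c_1>0$ and $\rho$ is the squared norm for some closed algebraic embedding of $X$ in affine space.
\end{definition}

A squared norm $\rho$ has finitely many critical values, because it is semialgebraic.
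Its Liouville vector field $Z$ is complete, because $0\leq d\rho(Z)\leq\rho$.
Thus, an admissible potential makes $X$ a Liouville manifold of finite type.
Up to symplectomorphism, this manifold depends only on the complex manifold $X$; see \cite{EG} and \cite[Chapter 11]{CE}.

The following lemma lets us prescribe a potential near a compact set.

\begin{lemma}\label{lemma potential}
Let $\rho$ be a Stein potential, and let $A\subset\{\rho<1\}$ be compact.
Let $\phi_0$ be a smooth psh function on a neighborhood of $\{\rho\leq 2\}$ which is strictly psh at the points of $A$.
Then there is a Stein potential $\phi$ which equals $\phi_0$ near $A$, and equals $c_1\rho-c_2$, with $c_1>0$, outside a compact set.
\end{lemma}
\begin{proof}
Choose a cutoff function $\chi$ which equals $1$ near $A$, and whose support is a compact subset of the open set where $\phi_0$ is strictly psh.
Put $\phi_1=\phi_0+\epsilon(1-\chi)\rho$.
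For small $\epsilon>0$, this function is strictly psh on the support of $\chi$, by compactness.
Off the support, it is the sum of a psh function and a strictly psh function.

For large $c$, the function $c(\rho-\frac32)$ is less than $\phi_1-1$ on $\{\rho\leq 1\}$, and greater than $\phi_1+1$ near $\{\rho=2\}$.
Let $\phi$ be a regularized maximum of these two functions on $\{\rho\leq 2\}$, and let $\phi=c(\rho-\frac32)$ elsewhere.
\end{proof}

\subsection{Teardrops and Floer cohomology}
Let $\phi$ be a Stein potential on $X$, and let $\iota:L\to X$ be a Lagrangian immersion of a closed connected manifold.
It is {\em exact} if $\iota^*\lambda_\phi$ is exact.
It is {\em generic} if its self-intersections are transverse double points.
Let $D$ be the closed unit disk.

\begin{definition}
A {\em teardrop} is a non-constant continuous map $u:D\to X$ of finite area, holomorphic in the interior and smooth on $D\setminus\{1\}$, together with a continuous map $\bar u:\partial D\setminus\{1\}\to L$ such that $\iota\circ\bar u=u$.
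We call $\iota$ {\em teardrop-free} if it is exact, generic, and has no teardrop.
\end{definition}

Floer theory for immersed Lagrangians was developed in \cite{Aka, AJ, AB}.
The next proposition is of a well-known type.
We give the proof in order to make clear that it only uses the absence of teardrops for the given complex structure.

\begin{proposition}\label{prop Floer}
If $\iota$ is teardrop-free, then its Floer cohomology over $\Z/2$ is defined, with no bounding cochain, and is non-zero.
In particular, no compactly supported Hamiltonian isotopy displaces $\iota(L)$.
\end{proposition}
\begin{proof}
Choose a compactly supported Hamiltonian whose time-one map $\psi$ makes $\psi\circ\iota$ transverse to $\iota$.
The Floer complex is generated by the pairs $(p_0,p_1)\in L\times L$ with $\psi(\iota(p_0))=\iota(p_1)$.
We use the usual Floer equations \cite[Section 8]{Sei08}, with the following conventions.
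\begin{itemize}
\item A solution on a surface $\Sigma$ includes a continuous lift $\bar u:\partial\Sigma\to L$ of its boundary values.
\item The perturbation data are compactly supported in $X$, and the almost complex structure is $J$ over $\partial\Sigma$.
\end{itemize}
Locally, the boundary condition is an embedded Lagrangian.
Thus, Fredholm theory and gluing are unchanged.
Transversality is achieved by perturbing over the interior of $\Sigma$.

We check compactness.
Solutions stay in a compact set, by the maximum principle for $\phi$.
Their energy is bounded, because $\iota^*\lambda_\phi$ is exact.
We apply Gromov compactness for immersed boundary conditions; see \cite{IS} and \cite[Section 4]{AJ}.
It says that a sequence of solutions has a subsequence converging to a broken solution with stable trees of holomorphic spheres and disks attached.
Each disk is continuous and has finite area, and its boundary lifts to $L$ away from the nodes.

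There are no spheres, since $\omega_\phi$ is exact.
If a tree of disks occurs, consider a disk in it which is farthest from the root.
This disk has one node, and at most one marked point in the moduli spaces which we use.
By stability it is non-constant, so it is a teardrop.
Hence there is no bubbling.
As in the embedded exact case, the differential squares to zero, and continuation maps show that the cohomology is independent of the choices.

Fix a point $p\in L$.
Counting solutions on the disk with one outgoing end defines a cocycle $e$.
Counting solutions on the disk with one incoming end, such that $\bar u$ takes the value $p$ at a fixed boundary point, defines a cochain map $\varepsilon$ to $\Z/2$.
Glue the two disks, and then deform the perturbation to zero.
This shows that $\varepsilon(e)$ is the number of $J$-holomorphic maps $u:D\to X$ with a lift $\bar u:\partial D\to L$ such that $\bar u(1)=p$.
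Such a map has zero area, by exactness.
Thus, there is exactly one, the constant map, and it is regular.
We conclude that $\varepsilon(e)=1$, so the class of $e$ is non-zero.

Finally, a Hamiltonian displacing $\iota(L)$ would give a complex with no generators.
\end{proof}

\begin{corollary}\label{cor consequences}
Suppose that $X$ has dimension $n$, and has a teardrop-free immersion for an admissible potential $\phi$.
Then $SH^*(X;\Z/2)\neq 0$, and $X$ is neither symplectomorphic nor biholomorphic to $\C^n$.
\end{corollary}
\begin{proof}
Every compact subset of the standard $\C^n$ is displaceable.
By Proposition \ref{prop Floer}, $(X,\omega_\phi)$ is therefore not standard.

Suppose that $X=\C^n$ as a complex manifold.
Apply Lemma \ref{lemma potential} with $A=\iota(L)$, $\phi_0=\phi$, and $\rho=\|z\|^2/R$ for large $R$.
The immersion is teardrop-free for the resulting potential.
This potential is a compactly supported perturbation of a multiple of $\|z\|^2$, up to a constant.
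Linear interpolation and Moser's argument show that its symplectic form is standard.
This contradicts Proposition \ref{prop Floer}.

For the first claim, we use Viterbo's argument, as presented in \cite[Section 5]{Sei06}.
Counting solutions on a half-cylinder, with a boundary lift through $p$, defines a linear map $SH^*(X;\Z/2)\to\Z/2$.
The gluing argument above shows that it sends the unit to $1$.

For this construction, one replaces $J$ near infinity by a compatible $J'$ of contact type, so we must check that no teardrops appear.
Take $J'=J$ on $\{\phi\leq c+1\}$, where $c>\max\phi\circ\iota$.
Let $u$ be a $J'$-holomorphic teardrop, let $c'\in(c,c+1)$ be a regular value of $\phi\circ u$, and put $\Sigma=\{\phi\circ u\geq c'\}$.
The area of $u|_\Sigma$ is $\int_{\partial\Sigma}u^*\lambda_\phi$.
This is the outward flux of the gradient of $\phi\circ u$, so it is not positive.
Hence $\Sigma$ is empty and $u$ is $J$-holomorphic, a contradiction.
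\end{proof}

\section{Construction of the Lagrangians}\label{section construction}
Let $d,a\geq 2$, and put
\[X=X_{d,a}(q):=\{x+y(x^d+z^a)+q(t)=0\}\subset\C^{r+3}.\]
The polynomial $x+y(x^d+z^a)$ has no critical points, so $X$ is smooth.
We have
\[H'=X_{2,3}(t_1^2),\qquad M'\cong X_{2,3}(t_1^2+t_2^2+t_3^2).\]
Sections \ref{subsection cover} and \ref{subsection potential} apply to all exponents.
In Section \ref{subsection sphere}, we specialize to $H'$ and $M'$.

\subsection{A covering of $X\setminus\{y=0\}$}\label{subsection cover}
Consider the smooth hypersurface
\[V=\{\xi+\xi^d+\zeta^a+q(\tau)=0\}\subset\C^{r+2},\]
with the potential $|\xi|^2+|\zeta|^2+\|\tau\|^2$.
Let $\lambda_V$ be its Liouville form.
Choose a common multiple $N$ of $a,b_1,\ldots,b_r$, and put $e=Nd/a$.
We define
\begin{gather}
\pi:\C^*\times V\to X^\circ:=X\setminus\{y=0\},\notag\\
x=\sigma^N\xi,\qquad y=\sigma^{-N(d-1)},\qquad z=\sigma^{e}\zeta,\qquad t_i=\sigma^{N/b_i}\tau_i.\label{eqn cover}
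\end{gather}
This substitution turns the equation of $X$ into $\sigma^N$ times the equation of $V$.
The map $\pi$ is a finite covering, since it is the pullback along $y$ of the covering $\sigma\mapsto\sigma^{-N(d-1)}$ of $\C^*$.

The regular function
\begin{equation}\label{eqn C}
C=y^dz^{a(d-1)}\qquad\text{satisfies}\qquad C\circ\pi=\zeta^{a(d-1)}.
\end{equation}
In particular, $C\circ\pi$ does not depend on $\sigma$.

\subsection{A Stein potential on $X$}\label{subsection potential}
Let $K\subset V$ be an embedded Lagrangian sphere on which $\zeta$ does not vanish.
We set
\[\widetilde L=\{(\sigma,\xi,\zeta,\tau)\in\C^*\times K \;:\; |\sigma|^{2e}|\zeta|=1\}\cong S^1\times S^{r+1}.\]

\begin{lemma}\label{lemma exact}
There is an admissible potential $\phi$ on $X$ such that $\pi^*\lambda_\phi$ is exact on $\widetilde L$.
\end{lemma}
\begin{proof}
Consider the function
\begin{equation}\label{eqn phi0}
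\phi_0=|x|^2|y|^{\frac{2}{d-1}}+\sum_{i=1}^r|t_i|^2|y|^{\frac{2}{b_i(d-1)}}+\frac12\left(|y|^{\frac{4d}{a(d-1)}}+|z|^4\right).
\end{equation}
By \eqref{eqn cover},
\[\phi_0\circ\pi=|\xi|^2+\|\tau\|^2+\frac12\left(|\sigma^{-e}|^4+|\sigma^e\zeta|^4\right).\]
The functions $\xi$, $\tau_i$, $\sigma^{-2e}$ and $\sigma^{2e}\zeta^2$ define an immersion where $\zeta\neq0$.
Hence $\phi_0$ is strictly psh along $\pi(\widetilde L)$.

By \eqref{eqn lambda}, the last term contributes
\[-2e|\sigma|^{-4e}\,d\arg\sigma+2|\sigma|^{4e}|\zeta|^4\,(e\,d\arg\sigma+d\arg\zeta)\]
to the Liouville form.
On $\widetilde L$, both $|\sigma|^{-4e}$ and $|\sigma|^{4e}|\zeta|^4$ equal $|\zeta|^2$.
Thus, the contribution is $2|\zeta|^2d\arg\zeta$, which is the Liouville form of $|\zeta|^2$.
It follows that $\pi^*\lambda_{\phi_0}|_{\widetilde L}$ is the pullback of $\lambda_V|_K$.
This form is exact, because $K$ is a Lagrangian sphere of dimension at least $2$.

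It remains to make $\phi_0$ into an admissible potential.
Choose $\delta>0$ less than the minimum of $|y|$ on $\pi(\widetilde L)$.
Let $w(y)$ be a smooth subharmonic function on $\C$ which equals $\log|y|$ for $|y|\geq\delta$.
Replace $|y|$ by $\exp w(y)$ in \eqref{eqn phi0}.
Every term then has the form $|h|^2\exp(cw(y))$, with $h$ holomorphic and $c\geq 0$, so it is smooth and psh on all of $X$.
Now apply Lemma \ref{lemma potential}, with $A=\pi(\widetilde L)$ and with $\rho$ a small multiple of the squared norm on $\C^{r+3}$.
\end{proof}

\subsection{A Lagrangian sphere for $H'$ and $M'$}\label{subsection sphere}
Suppose that $d=2$, $a=3$, and that every $b_i$ is $2$.
Then $V$ is the $A_2$ Milnor fiber
\[\left(\xi+\tfrac12\right)^2+\tau_1^2+\cdots+\tau_r^2=\tfrac14-\zeta^3.\]
Let $\gamma$ be the straight segment from $4^{-1/3}$ to $4^{-1/3}\exp(2\pi i/3)$, and let $S^r\subset\R^{r+1}\subset \C^{r+1}$ be the unit sphere.
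The set
\begin{equation}\label{eqn K}
K=\left\{(\xi,\zeta,\tau)\;:\;\zeta\in\gamma,\quad \left(\xi+\tfrac12,\tau\right)\in\sqrt{\tfrac14-\zeta^3}\cdot S^r\right\}
\end{equation}
is the matching cycle over $\gamma$.
It is an embedded Lagrangian sphere \cite[Section 6]{KS}.
The function $\zeta$ does not vanish on $K$, and its argument takes values in $[0,2\pi/3]$.

\section{Absence of teardrops}\label{section teardrops}

\subsection{A criterion}
\begin{definition}
Let $h$ be a continuous function on a compact connected space.
If $h$ is nowhere zero and has a continuous real-valued argument $\vartheta$, then its {\em angular width} is $\max\vartheta-\min\vartheta$.
Otherwise, its angular width is infinite.
\end{definition}

\begin{lemma}\label{lemma criterion}
Let $X$ be a smooth affine variety with a Stein potential $\phi$.
Let $X^\circ\subset X$ be open, and let $\pi:\widetilde X\to X^\circ$ be a holomorphic covering.
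Let $\widetilde L\subset\widetilde X$ be a closed connected embedded Lagrangian on which $\pi^*\lambda_\phi$ is exact.
Assume one of the following.
\begin{enumerate}
\item There are holomorphic functions $h_1,h_2$ on $X$ and integers $\mu_1,\mu_2\geq\mu\geq1$ such that $h_1h_2$ vanishes on $X\setminus X^\circ$, and $(h_1^{\mu_1}h_2^{\mu_2})\circ\pi$ has angular width less than $2\pi\mu$ on $\widetilde L$.
\item There is a holomorphic function $h$ on $X$ such that $|h|<1$ on $\pi(\widetilde L)$ and $|h|\geq 1$ on $X\setminus X^\circ$.
\end{enumerate}
Then a small perturbation of $\pi|_{\widetilde L}$ is teardrop-free.
\end{lemma}
\begin{proof}
In a Weinstein neighborhood, replace $\widetilde L$ by the graph of the differential of a small function.
The new Lagrangian is embedded and exact, and assumptions 1 and 2 persist.
The $1$-jets of the function at distinct points can be varied independently.
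Thus, for a generic function, $\iota=\pi|_{\widetilde L}$ is a generic immersion.

Let $(u,\bar u)$ be a teardrop.
We first show that $u(D)\subset X^\circ$.
Under assumption 2, this is the maximum principle for $h\circ u$.

Under assumption 1, put $C=h_1^{\mu_1}h_2^{\mu_2}$, and let $\vartheta$ be a continuous argument of $C\circ\pi$ on $\widetilde L$.
The function $C\circ u$ is non-zero on $\partial D$, and $\vartheta\circ\bar u$ is a continuous argument for it on $\partial D\setminus\{1\}$.
Hence its winding number along $\partial D$ is less than $\mu$.
On the other hand, this winding number is
\[\mu_1\cdot\#\{h_1\circ u=0\}+\mu_2\cdot\#\{h_2\circ u=0\},\]
where zeros are counted with multiplicity.
Since $\mu_1,\mu_2\geq\mu$, there are no zeros.
This proves that $u(D)\subset X^\circ$.

Now lift $u$ to a map $\tilde u:D\to\widetilde X$ with $\tilde u(-1)=\bar u(-1)$.
By uniqueness of path lifting, $\tilde u=\bar u$ on $\partial D\setminus\{1\}$.
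Thus, $\tilde u$ is a holomorphic disk of finite area with boundary on the embedded Lagrangian $\widetilde L$.
By removal of singularities \cite[Theorem 4.1.2]{MS}, it is smooth at $1$.
By exactness and Stokes' theorem, its area is zero.
So $u$ is constant, a contradiction.
\end{proof}

\subsection{Proof of the conjecture}
\begin{proposition}\label{prop width}
Let $V$ be as in Section \ref{subsection cover}.
Suppose that $V$ contains an embedded Lagrangian sphere on which the angular width of $\zeta$ is less than
\[\frac{2\pi}{a}\cdot\frac{d}{d-1}.\]
Then $X_{d,a}(q)$ has a teardrop-free immersion of $S^1\times S^{r+1}$ for an admissible potential.
\end{proposition}
\begin{proof}
Let $\widetilde L$ and $\phi$ be given by Lemma \ref{lemma exact}.
By \eqref{eqn C}, the function $(y^dz^{a(d-1)})\circ\pi$ has angular width less than $2\pi d$ on $\widetilde L$.
Moreover, $a(d-1)\geq 2(d-1)\geq d$.
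Thus, assumption 1 of Lemma \ref{lemma criterion} holds with $h_1=y$, $h_2=z$ and $\mu=d$.
\end{proof}

\begin{theorem}\label{thm main}
For admissible potentials, $H'$ and $M'$ have teardrop-free immersions of $S^1\times S^2$ and $S^1\times S^4$, respectively.
These immersions have non-zero Floer cohomology over $\Z/2$ and are not displaceable.
\end{theorem}
\begin{proof}
On the sphere \eqref{eqn K}, the angular width of $\zeta$ is $2\pi/3$.
The bound in Proposition \ref{prop width} is $4\pi/3$.
Apply that proposition with $r=1$ and with $r=3$, and then apply Proposition \ref{prop Floer}.
\end{proof}

\section{The first generalization}\label{section first}
The only step which used the exponents of $H'$ and $M'$ was the construction of the sphere \eqref{eqn K}.
In this section, we construct such a sphere for all exponents.
It is a Lagrangian smoothing of a join of pairs of points, in the style of Pham's cycles \cite{Pha}.

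\begin{lemma}\label{lemma sphere}
Let $n\geq2$, and let $g_0,\ldots,g_n$ be non-constant polynomials in one variable.
Assume that each $g_j$ has a multiple zero, and has no critical value in the real interval $(0,2)$.
Put $F=\sum_j g_j(z_j)$, and assume that $1$ is a regular value of $F$.
Then $F^{-1}(1)\subset\C^{n+1}$ contains an embedded sphere $K$ which is Lagrangian for the Euclidean form.

If $g_n(z_n)=cz_n^a$, then for every $\eta>0$ one can choose $K$ so that the angular width of $z_n$ on $K$ is less than $2\pi/a+\eta$.
\end{lemma}
\begin{proof}
{\em An isotropic sphere.}
At a multiple zero of $g_j$, choose two adjacent branches of $g_j^{-1}(\R_{>0})$.
They extend over $(0,2)$ as disjoint arcs.
Together with the zero, they form an injective path defined on $I=[-\frac65,\frac65]$, along which $g_j$ takes the value $s^2$ at time $s$.
Given a small $\delta>0$, we round off this path at $s=0$ and obtain a smooth embedding $\gamma_j:I\to\C$ such that
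\begin{equation}\label{eqn gamma}
g_j(\gamma_j(s))=s^2\ \text{ for } |s|\geq\delta,\qquad |g_j(\gamma_j(s))|\leq\delta^2\ \text{ for } |s|\leq\delta.
\end{equation}
If $g_n=cz_n^a$, the two branches are rays bounding a sector of angle $2\pi/a$.
In that case, we take $\gamma_n$ to lie in this closed sector and to avoid the origin.

The product $\Gamma=\prod_j\gamma_j(I)$ is Lagrangian in $\C^{n+1}$.
Put $S=\Gamma\cap\{\Re F=1\}$.
For small $\delta$, the set $S$ lies in the interior of $\Gamma$.
At each point of $S$, some index $j$ satisfies $\Re g_j\geq\frac1{n+1}>\delta^2$.
We call such an index {\em large}.
For a large index, $g_j(\gamma_j(s))=s^2$ near the given point, so $1$ is a regular value of $\Re F|_\Gamma$.
The same remains true while we interpolate linearly between the functions $\Re g_j(\gamma_j(s))$ and $s^2$.
Hence $S$ is diffeomorphic to the round sphere $\{\sum s_j^2=1\}$.

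\medskip
{\em Moving the sphere into the fiber.}
Let $Y$ be the vector field $\dot z_j=i\,\overline{g_j'(z_j)}$, and let $\varphi_t$ be its local flow.
Up to a constant factor, $Y$ is the Hamiltonian vector field of $\Re F$.
Along the flow,
\begin{equation}\label{eqn flow}
\frac{d}{dt}\,g_j(z_j)=i\,|g_j'(z_j)|^2\qquad\text{for every } j.
\end{equation}
A large coordinate of a point of $S$ lies in a compact set which does not depend on $\delta$, and on which $g_j'\neq0$.
Thus, there are constants $t_0,c_0>0$, independent of $\delta$, with the following property.
The trajectory of any point of $S$ exists for $|t|\leq t_0$, stays in a fixed compact set, and satisfies $\frac{d}{dt}\Im F\geq c_0$.

By \eqref{eqn gamma}, we have $|\Im F|\leq(n+1)\delta^2$ on $S$.
So, for small $\delta$, there is a smooth function $T$ on $S$, with $|T|\leq(n+1)\delta^2/c_0<t_0/2$, such that
\[\Phi(p):=\varphi_{T(p)}(p)\in F^{-1}(1).\]
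We claim that $\Phi$ is a Lagrangian embedding.
\begin{itemize}
\item For $v\in T_pS$, we have $d\Phi(v)=d\varphi_{T(p)}(v+dT(v)Y)$.
Since $S$ is isotropic and $\omega(Y,\cdot)$ vanishes on it, $\Phi^*\omega=0$.
\item If $j$ is large at $p$, then $\Im g_j$ vanishes on $\Gamma$ near $p$, while its derivative along $Y$ is positive.
Hence $Y$ is not tangent to $S$, and $\Phi$ is an immersion.
\item Suppose that $\Phi(p)=\Phi(p')$.
Then $p'=\varphi_t(p)$ with $|t|\leq t_0$.
By \eqref{eqn flow}, an index $j$ which is large at $p$ is also large at $p'$, so $\Im g_j$ vanishes at both points.
But $\Im g_j$ is non-decreasing along the trajectory, and has positive derivative at $p$.
Therefore $t=0$ and $p=p'$.
\end{itemize}
We put $K=\Phi(S)$.

\medskip
{\em The angular width.}
If $g_n=cz_n^a$, then $|\dot z_n|=a|c||z_n|^{a-1}$ along the flow.
Since $a\geq2$, the quantity $|\dot z_n|/|z_n|$ is bounded independently of $\delta$.
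Thus, $z_n$ stays non-zero, and its argument changes by $O(\delta^2)$.
On $S$, the angular width of $z_n$ is at most $2\pi/a$.
The last claim follows by taking $\delta$ small.
\end{proof}

\begin{theorem}\label{thm first}
For all $d,a\geq2$ and all $q$, the variety $X_{d,a}(q)$ has a teardrop-free immersion of $S^1\times S^{r+1}$ for an admissible potential.
It has non-zero Floer cohomology over $\Z/2$.
\end{theorem}
\begin{proof}
The critical points of $\xi+\xi^d$ are the solutions of $d\xi^{d-1}=-1$, and the value at such a point is $(1-\frac1d)\xi$.
Choose a critical point $\xi_0$, and put $\kappa=-(1-\frac1d)\xi_0$.
Then $V$ is given by
\[\left(1+\frac{\xi+\xi^d}{\kappa}\right)+\sum_{i=1}^r\frac{\tau_i^{b_i}}{\kappa}+\frac{\zeta^a}{\kappa}=1.\]
The first summand has a multiple zero at $\xi_0$.
Its critical values are the numbers $1-\xi_1/\xi_0$, where $\xi_1$ runs over the critical points.
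Since $|\xi_1/\xi_0|=1$, none of them lies in $(0,2)$.
The other summands are monomials of degree at least $2$.

Thus, Lemma \ref{lemma sphere} applies with $n=r+1$ and $z_n=\zeta$.
Since $d/(d-1)>1$, we can choose $\eta$ so that the sphere satisfies the hypothesis of Proposition \ref{prop width}.
That proposition and Proposition \ref{prop Floer} complete the proof.
\end{proof}

\section{The second generalization}\label{section second}
Let $p$ be the polynomial \eqref{eqn p}, and put
\[W=\{p(x,y,z)+q(t)=0\}\subset\C^{r+3},\qquad P=z^mx+\alpha(z),\qquad Q=z^my+\beta(z).\]
Here we use the second assumption of Lemma \ref{lemma criterion}.
The complement of $\{z=0\}$ in $W$ is a mapping torus of a Milnor fiber, and we place the Lagrangian in a part of it from which no holomorphic disk can reach $\{z=0\}$.
This is close in spirit to McLean's theorem \cite{McL} that a Kaliman modification has the symplectic cohomology of the divisor complement which it contains.
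We do not use that theorem.

\begin{theorem}\label{thm second}
The variety $W$ is smooth, and has a teardrop-free immersion of $S^1\times S^{r+1}$ for an admissible potential.
It has non-zero Floer cohomology over $\Z/2$.
\end{theorem}
\begin{proof}
{\em The covering.}
On $\{z=0\}$, we have $P=1$ and $\partial p/\partial x=k$.
In particular, $W$ is smooth there.
On $\{z\neq0\}$, the functions $P,Q,z,t$ are coordinates, and $W^\circ:=W\setminus\{z=0\}$ is given by
\[P^k-Q^l+z^mq(t)=z.\]
Let $N$ be a common multiple of $k,l,b_1,\ldots,b_r$, and put
\[V'=\{\xi_1^k-\xi_2^l+q(\tau)=1\}\subset\C^{r+2}.\]
The formulas
\[z=\sigma^N,\qquad P=\sigma^{N/k}\xi_1,\qquad Q=\sigma^{N/l}\xi_2,\qquad t_i=\sigma^{-N(m-1)/b_i}\tau_i\]
define a covering $\pi:\C^*\times V'\to W^\circ$.
Since $V'$ is smooth, so is $W^\circ$.

\medskip
{\em The Lagrangian.}
By Lemma \ref{lemma sphere}, $V'$ contains an embedded Lagrangian sphere $K$ of dimension $r+1\ge 2$.
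For $\epsilon>0$, put
\[\widetilde L=\{|\sigma|^N=\epsilon\}\times K.\]
We fix $\epsilon$ so small that $|P|<\frac14$ on $\pi(\widetilde L)$.

\medskip
{\em The potential.}
On $W^\circ$, define
\[\phi_0=|P|^2|z|^{-2/k}+|Q|^2|z|^{-2/l}+\sum_{i=1}^r|t_i|^2|z|^{2(m-1)/b_i}+\left(\log|z|-\log\epsilon\right)^2.\]
Its pullback to $\C^*\times V'$ is
\[|\xi_1|^2+|\xi_2|^2+\|\tau\|^2+(N\log|\sigma|-\log\epsilon)^2,\]
which is strictly psh.
By \eqref{eqn lambda}, the Liouville form of the last term vanishes on $\widetilde L$.
Hence $\pi^*\lambda_{\phi_0}$ is exact on $\widetilde L$.

Let $\rho=4|P|^2+\epsilon'\|(x,y,z,t)\|^2$, where $\epsilon'>0$ is so small that $\rho<1$ on $\pi(\widetilde L)$.
This is the squared norm for a closed embedding of $W$.
On $\{z=0\}$ we have $\rho\geq4$, so $\{\rho\leq2\}\subset W^\circ$.
Lemma \ref{lemma potential} now gives an admissible potential on $W$ which equals $\phi_0$ near $\pi(\widetilde L)$.

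\medskip
Finally, $|P|<1$ on $\pi(\widetilde L)$, and $P=1$ on $W\setminus W^\circ$.
Thus, assumption 2 of Lemma \ref{lemma criterion} holds with $h=P$.
That lemma and Proposition \ref{prop Floer} complete the proof.
\end{proof}

\end{document}
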